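\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\calclayout

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ztwo}{\mathbb{Z}_{(2)}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\GC}{\mathrm{GC}_2}
\newcommand{\ICG}{\mathrm{ICG}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\tder}{tder}
\DeclareMathOperator{\sder}{sder}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[The pentagon obstruction and the graph complex]{Special derivations, the pentagon obstruction and the first cohomology of the graph complex}
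\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The obstruction to solving the pentagon equation weight by weight is a Harrison 4-cocycle with values in the Drinfeld--Kohno Lie algebra. We prove that every such cocycle is a coboundary. It follows that the first cohomology of Kontsevich's graph complex $\GC$ vanishes in all loop orders, which is the Drinfeld--Kontsevich conjecture.

The cocycle has a primitive among the special derivations of a free Lie algebra. We derive a relation for this primitive over $\Q$ and reduce it modulo 2. In characteristic 2, a generator of a free algebra can be written as a sum of two elements of square zero, and repeated use of this splitting trivializes the cocycle. The argument is purely algebraic and does not use the existence of associators.
\end{abstract}

\maketitle

\tableofcontents

\section{Motivation: the pentagon obstruction}

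Let $\ft_m$ be the Drinfeld--Kohno Lie algebra. It has generators $t_{ij}=t_{ji}$ of weight 1, where $1\le i\ne j\le m$, and relations
$$
[t_{ij},t_{kl}]=0,\qquad [t_{ij},t_{ik}+t_{jk}]=0
$$
for distinct indices. A Drinfeld associator is an element $\Phi\in\exp(\ft_3)$ which satisfies two hexagon equations and the pentagon equation
$$
\Phi^{1,2,34}\,\Phi^{12,3,4}=\Phi^{2,3,4}\,\Phi^{1,23,4}\,\Phi^{1,2,3}.
$$

The Lie algebra $\ft_m$ sits inside the larger Lie algebra $\sder_m$ of special derivations, which is the setting of the Kashiwara--Vergne problem \cite{AT}. Alekseev, Naef, Xu and Zhu \cite{ANXZ} showed that in this larger setting the pentagon equation turns into the last descent equation for the second Chern class. That equation is linear, and the complex which governs it is almost acyclic. The corresponding complex for $\ft_m$ is much less well understood. Its differential is
\begin{equation}\label{eq:d}
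du=u^{2,\dots,m+1}+\sum_{i=1}^m(-1)^i\,u^{1,\dots,i\,(i+1),\dots,m+1}+(-1)^{m+1}u^{1,\dots,m}.
\end{equation}

Suppose that one constructs $\Phi$ weight by weight. At each step the hexagon equations can be solved. The remaining error in the pentagon equation is an element $\delta\in\ft_4$ which satisfies $d\delta=0$ and is killed by the signed shuffle sums. In other words, it is a \emph{Harrison cocycle}. The construction can be continued if $\delta$ is a coboundary. The question whether all Harrison 4-cocycles are coboundaries goes back to the work of Drinfeld \cite{Dr} and Bar-Natan \cite{BN}. Drinfeld bypassed it by means of the Knizhnik--Zamolodchikov equation.

Kontsevich \cite{K1} met the same problem in deformation quantization. His graph complex $\GC$ is spanned over $\Q$ by connected graphs without loop edges, with vertices of valence at least three and with odd edges. A graph with $E$ edges and loop order $g$ has degree $E-2g$, and the differential splits vertices. Willwacher \cite{W1} proved that $H^{<0}(\GC)=0$ and that $H^0(\GC)$ is the Grothendieck--Teichm\"uller Lie algebra. The latter is free on generators of weights $3,5,7,\dots$, by Brown's theorem \cite{Br} and the recent proof of the Deligne--Drinfeld conjecture by OpenAI \cite{OAI} (see also \cite{W3,ES,H}). The vanishing of the next group $H^1(\GC)$ is known as the Drinfeld--Kontsevich conjecture; see \cite{W1,K2} for background. To our knowledge, it had only been checked by computer in small loop orders (see \cite{W2}).

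We settle both problems.

\begin{thm}\label{thm:main}
Over $\Q$, every Harrison cocycle $\delta\in\ft_4$ is of the form $d\psi$ with $\psi\in\ft_3$.
\end{thm}

\begin{thm}\label{thm:GC}
$H^1(\GC)=0$.
\end{thm}

Thus the inductive construction of associators succeeds for an algebraic reason. There is also a consequence for moduli spaces of curves. Chan, Galatius and Payne \cite{CGP1} identified $\mathrm{Gr}^W_{6g-6}H^{4g-6-k}(\mathcal M_g,\Q)$ with the dual of the loop order $g$ part of $H^k(\GC)$. This gives the following statement.

\begin{cor}
For all $g\ge2$, one has $\mathrm{Gr}^W_{6g-6}H^{4g-7}(\mathcal M_g,\Q)=0$.
\end{cor}

Our proof starts from the acyclicity which underlies \cite{AT,ANXZ}: one has $\delta=dh$ with $h\in\sder_3$. We then work modulo 2 and divide by squares of generators. This idea is taken from \cite{OAI}, and the homomorphism $\kappa$ of Section~\ref{sec:fold} is a variant of operators in Willwacher's representation of $\ft_4$ in \cite{W3}. Those papers determine the kernel of $d:\ft_3\to\ft_4$. We are concerned with its image, and we do not use their theorems.

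In outline, let $\cP\subset\ft_4$ be the sum of the five faces of the pentagon. It is enough to show that $\delta\in\cP$. Three applications of $\kappa$ give $\delta\in\cP+(t_{14}^2)$. A relation coming from characteristic zero, together with an injectivity statement for free algebras, converts this into $\delta\in\cP+(t_{34}^2)$. A fourth application of $\kappa$ gives $\delta\in\cP$.

Section~\ref{sec:zero} recalls special derivations, deduces Theorem~\ref{thm:GC} from Theorem~\ref{thm:main}, and reduces the latter to a statement over $\F$. That statement is proved in Section~\ref{sec:two}.

\section{Braids and special derivations}\label{sec:zero}

\subsection{Derivations of free Lie algebras}

The ground ring $\Bbbk$ is $\Q$, $\Ztwo$ or $\F$. Let $\Lie_m$ be the free Lie algebra on $x_1,\dots,x_m$, graded by weight. All elements are homogeneous unless stated otherwise. An element $u=(u_1,\dots,u_m)$ of $\tder_m=\Lie_m^{\times m}$ acts by the derivation $u(x_i)=[x_i,u_i]$, and the bracket is
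\begin{equation}\label{eq:bracket}
[u,v]_i=u(v_i)-v(u_i)+[u_i,v_i].
\end{equation}
These are the conventions of \cite{AT}. The subalgebra $\sder_m$ is defined by $\sum_i[x_i,u_i]=0$. In each weight it is the kernel of a surjection of free modules, so it commutes with change of the ground ring.

We need a more symmetric description. Put $x_0=-x_1-\dots-x_m$. Then $\sder_m$ is the space of tuples $(u_0,\dots,u_m)$ with $\sum_{i=0}^m[x_i,u_i]=0$, modulo the tuples $(w,\dots,w)$, which form an ideal for \eqref{eq:bracket}. \emph{Components will always be normalized by $u_0=0$.} Any map $f:\{0,\dots,m'\}\to\{0,\dots,m\}$ induces a Lie homomorphism
$$
f^*:\sder_m\to\sder_{m'},\qquad (f^*u)_k=u_{f(k)}\Big(x_i\mapsto\sum_{f(l)=i}x_l\Big).
$$
We write $f^*u=u^{f^{-1}(1),\dots,f^{-1}(m)}$. In particular, all permutations of $\{0,\dots,m\}$ act on $\sder_m$. Formula \eqref{eq:bracket} shows that, for special $u$ and $v$,
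\begin{equation}\label{eq:commute}
[u^{I_1,\dots,I_m},v^{J_1,\dots,J_k}]=0\quad\text{if all the $J$'s are contained in one $I_j$.}
\end{equation}

For $0\le i\neq j\le m$, let $t_{ij}$ be the tuple with $x_j$ in place $i$, $x_i$ in place $j$, and zeros elsewhere. Let $e_i$ be the tuple whose only non-zero entry is $x_i$ in place $i$. The $e_i$ are central, and
\begin{equation}\label{eq:central}
\sum_{j\ne i}t_{ij}=-2e_i,\qquad \sum_{1\le i<j\le m}t_{ij}=e_0-e_1-\dots-e_m .
\end{equation}
The $t_{ij}$ with $i,j\ge1$ define a homomorphism $\ft_m\to\sder_m$. Over any ring, $\ft_m=\Lie_{m-1}\rtimes\ft_{m-1}$, where $D\in\Lie_{m-1}$ corresponds to
$$
\ul D=D(t_{1m},\dots,t_{m-1,m}).
$$
The derivations $\ul D$ vanish modulo $x_m$. So \eqref{eq:bracket} gives
\begin{equation}\label{eq:linear}
(\ul D+\beta)_m\big|_{x_m=0}=D\qquad (D\in \Lie_{m-1},\ \beta\in\ft_{m-1}).
\end{equation}
By induction, $\ft_m$ is a subalgebra of $\sder_m$ and a direct summand as a module. By \eqref{eq:central}, the maps $f^*$ preserve $\ft$ in weights $\ge2$, and over $\F$ they preserve it in all weights.

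\subsection{Cosimplicial complexes}

A contravariant functor $F$ on the maps $f$ with $f(0)=0$ is a cosimplicial module. Its cofaces $d_0,\dots,d_{m+1}$ are the successive terms of \eqref{eq:d}. Examples are $V_m=\Bbbk x_1\oplus\dots\oplus\Bbbk x_m$, $\Lie$, $\tder=V\otimes\Lie$, $\sder$ and $\ft$. An element $u\in F_m$ is a \emph{Harrison cochain} if $\sum_\sigma\mathrm{sgn}(\sigma)u^{\sigma}=0$ for all $0<p<m$, where $\sigma$ runs over the shuffles of the words $1,\dots,p$ and $p+1,\dots,m$. For $m=3$ this gives
\begin{equation}\label{eq:harrison}
u^{1,2,3}-u^{2,1,3}+u^{2,3,1}=0,\qquad u^{3,2,1}=-u^{1,2,3}.
\end{equation}

\begin{lem}\label{lem:standard}
\begin{enumerate}
\item Over a field, the cohomology of $V^{\otimes k}$ is spanned by the class of $x_1\otimes\dots\otimes x_k$ in degree $k$. Over $\Q$, this class has a totally skew-symmetric representative.
\item Over $\Q$, the Harrison cochains form a natural direct summand of the complex $F$. For $V^{\otimes k}$ with $k\ge2$ this summand is acyclic, and for $V$ it carries the whole cohomology.
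\item A cocycle which lies in $\sum_{i=0}^m d_iF_{m-1}$ is a coboundary.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement follows from the Eilenberg--Zilber theorem. The second is the Hodge decomposition, in which the skew-symmetric class lies in the $k$-th component and the Harrison cochains form the first component (see \cite[\S\S4.5, 6.4]{L}). For the third, subtract $d\psi_0$ from $\sum_i d_i\psi_i$. The result lies in the subcomplex $\sum_{i\ge1}d_iF$, which is acyclic by the normalization theorem.
\end{proof}

Over $\Q$, the weight $n$ parts of $\Lie$ and $\sder$ are direct summands of $V^{\otimes n}$ and $V^{\otimes(n+1)}$. So the lemma applies to them.

\subsection{From graphs to braids}

The following comparison is known in various forms (cf.\ \cite{SW,W1}). It shows that Theorem~\ref{thm:main} implies Theorem~\ref{thm:GC}.

\begin{pro}
For $g\ge2$, the loop order $g$ part of $H^j(\GC)$ embeds in the weight $g$ part of the Harrison cohomology of $\ft$ in degree $j+3$.
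\end{pro}

\begin{proof}
Let $\ICG(m)$ be the complex of internally connected graphs with $m$ external vertices and at least trivalent internal vertices. A graph with $E$ edges and $N$ internal vertices has degree $1-E+2N$ and weight $E-N$. By \cite{SW}, the cohomology of $\ICG(m)$ is $\ft_m$, placed in degree $0$, and this identification is compatible with cofaces and permutations. In weight $g\ge2$ we have
$$
\ICG(m)=\bigoplus_{k\ge1}\big(G_k\otimes V_m^{\otimes k}\big)_{S_k},
$$
where $G_k$ is spanned by connected graphs with $k$ labelled legs.

Consider the double complex of Harrison cochains of $\ICG$. In a fixed weight the graph degree is bounded, so both spectral sequences converge. One of them gives the Harrison cohomology of $\ft$. By Lemma~\ref{lem:standard}(2), the other gives the cohomology of $G_1$ shifted by one. Attaching a leg to a graph of degree $j$ and loop order $g$ in $\GC$ yields an element of $G_1$ of degree $j+2$ and weight $g$.

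It remains to see that $\GC$ is a retract of $G_1$. As in \cite{CGP2}, pass to the dual complexes, where the differential contracts edges. Send $\Gamma$ to $\sum_v(\mathrm{val}(v)-2)\,\Gamma_v$, where $\Gamma_v$ has a leg at $v$. This is a chain map because $\mathrm{val}-2$ is additive under contraction. In the other direction, remove the leg, and declare the result to be zero if it has a bivalent vertex. This is a chain map because the two contractions at such a vertex cancel. The composition is multiplication by $2g-2$.
\end{proof}

\subsection{A relation in characteristic zero}

From now on we fix a weight $n\ge3$. In weights $1$ and $2$ there are no non-zero normalized cochains in $\ft_4$, so Theorem~\ref{thm:main} is trivial there.

\begin{pro}\label{prop:relation}
Let $h\in\sder_3$ be a Harrison cochain of weight $n$ over $\Q$ such that $dh\in\ft_4$. Then
$$
S=[t_{12},h^{1,2,3}]+[t_{13},h^{1,3,2}]
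$$
belongs to $\ft_3$.
\end{pro}

\begin{proof}
Clearly $S^{1,3,2}=S$. Since $t_{12}+t_{13}+t_{23}$ is central, \eqref{eq:harrison} gives $S^{2,1,3}=S$ as well.

Let $d'$ be the cosimplicial differential which leaves the first index alone. Thus
$$
d'S=S^{1,3,4}-S^{1,23,4}+S^{1,2,34}-S^{1,2,3}=[t_{12},A_2]+[t_{13},A_3]+[t_{14},A_4].
$$
Using $dh\in\ft_4$ for the orderings $1234$, $1324$, $1342$ and $1432$, we find modulo $\ft_4$
\begin{align*}
A_2&=-h^{1,23,4}+h^{1,2,34}-h^{1,2,3}\equiv h^{2,3,4}-h^{12,3,4},\\
A_3&=h^{1,3,4}-h^{1,23,4}+h^{1,34,2}-h^{1,3,2}\equiv h^{3,2,4}-h^{3,4,2}-h^{13,2,4}+h^{13,4,2},\\
A_4&=h^{1,4,3}-h^{1,4,23}+h^{1,34,2}\equiv -h^{4,3,2}+h^{14,3,2}.
\end{align*}
By \eqref{eq:commute} and \eqref{eq:harrison}, $d'S\equiv[t_{12}+t_{13}+t_{14},h^{2,3,4}]=0$. So $d'S\in\ft_4$.

Deleting the index $1$ kills $S$. Hence $d'S$ lies in the free Lie algebra on $t_{12},t_{13},t_{14}$. By Lemma~\ref{lem:standard}(1), it equals $d'\chi$ for some $\chi\in\ft_3$. By the same lemma, the 2-cocycle $S-\chi$ is the sum of a coboundary and an element which is skew-symmetric in the indices $2,3$. After symmetrizing in these indices, we obtain $Y\in\sder_2$ with
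\begin{equation}\label{eq:Y}
S\equiv d'Y=Y^{1,2}+Y^{1,3}-Y^{1,23}\pmod{\ft_3}.
\end{equation}
Put $\varphi=Y_2$. We will show that $\varphi=0$, which implies $Y=0$.

Since $S$ is symmetric, $X=d'Y-(d'Y)^{2,1,3}$ belongs to $\ft_3$. We have $X_1|_{x_1=0}=\varphi(x_2,x_3)$ and $X_2|_{x_2=0}=-\varphi(x_1,x_3)$. By \eqref{eq:linear}, $X=\varphi(t_{12},t_{13})=-\varphi(t_{12},t_{23})$. Therefore
$$
\varphi(x,y)=-\varphi(x,-x-y).
$$

Now restrict to $x_1+x_2+x_3=0$. There $t_{12}$ acts as $\ad x_3$, so for any $k\in\sder_3$
$$
[t_{12},k]_2-[t_{12},k]_3=[x_3,k_2-k_3]+[x_1,k_2-k_1]=0.
$$
The same holds for $[t_{13},k]$. It therefore holds for $S$ and for all commutators in $\ft_3$. Applied to \eqref{eq:Y}, this gives $\varphi(x,y)=\varphi(x,-x-y)$. Hence $\varphi=0$.
\end{proof}

\subsection{Reduction modulo two}

Let $\cQ$ be the weight $n$ part of $\ft_3+\sum_{i=0}^3d_i\sder_2$. It is spanned by $\ft_3$ and by the \emph{faces} $H^{2,3}$, $H^{12,3}$, $H^{1,23}$, $H^{1,2}$ with $H\in\sder_2$. The faces are pull-backs along the maps which merge two neighbours in the cyclic order $0,1,2,3$.

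Let $\iota$ be the permutation $(02)(13)$. It exchanges the faces $H^{2,3}$ with the faces $H^{1,23}$, and the faces $H^{12,3}$ with the faces $H^{1,2}$. By \eqref{eq:central}, it fixes each $t_{ij}$ up to a central element, so it acts trivially on $[\ft_3,\ft_3]$.

Let $\nu$ be the derivation
$$
\nu(x_1)=\nu(x_3)=0,\qquad\nu(x_2)=[x_1+x_3,x_2].
$$
Formula \eqref{eq:bracket} gives $[t_{13},k]_3-[t_{13},k]_1=\nu(k_3-k_1)$. For $K\in\sder_3$, put
\begin{equation}\label{eq:Xi}
\Xi(K)=[t_{12},K]_3-[t_{12},K]_1=t_{12}(K_3-K_1)+[x_2,K_2-K_1].
\end{equation}
Finally, let $\cN=\nu(\Lie_3)+\{\chi_3-\chi_1\mid\chi\in[\ft_3,\ft_3]\}$.

\begin{lem}\label{lem:Xi}
\begin{enumerate}
\item $\Xi(\cQ)\subset\cN$, and $\Xi(h)\in\cN$ for $h$ as in Proposition~\ref{prop:relation}.
\item If $\Xi(K)\in\cN$ and $K_3|_{x_3=0}=0$, then $\Xi(K)\in\nu(\Lie_3)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $[t_{12},K]\in[t_{13},\sder_3]+[\ft_3,\ft_3]$, then $\Xi(K)\in\cN$. This applies to $h$ and to $\ft_3$. It also applies to the faces, since each of them commutes with $t_{12}$ or with $t_{12}+t_{13}$.

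For (2), write $\Xi(K)=\nu(\alpha)+\chi_3-\chi_1$ and set $x_3=0$. The left hand side vanishes, because $K_3$ does and $t_{12}$ is central in $\sder_2$. So does $\chi_1$. We get $\chi_3|_{x_3=0}=-[x_1,\alpha|_{x_3=0}]$. By \eqref{eq:linear}, $\chi\in[t_{13},\ft_3]$, and so $\chi_3-\chi_1\in\nu(\Lie_3)$.
\end{proof}

\begin{lem}\label{lem:kernel}
Let $B$ be a non-negatively graded algebra over a field. Let $q\in B$ have positive degree, and assume that right multiplication by $q$ is injective. Then the derivation of the free product $B*\Bbbk[x]$ which kills $B$ and sends $x$ to $[q,x]$ has kernel $B$.
\end{lem}

\begin{proof}
The part of degree $p\ge1$ in $x$ is $B^{\otimes(p+1)}$. The only term of the derivation which changes the degree of the first factor is right multiplication of that factor by $q$.
\end{proof}

The whole of Section~\ref{sec:two} is devoted to the next statement.

\begin{thm}\label{thm:two}
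Let $h\in\sder_3$ have weight $n\geq 3$ over $\F$, and suppose that $dh\in\ft_4$. Assume that there is $K\in h+\cQ$ with $\iota K=K$ and $\Xi(K)\in\nu(\Lie_3)$. Then $h\in d\sder_2+\ft_3$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:two}]
Work in weight $n$. Let $W\subset\sder_3(\Q)$ be spanned by $d\sder_2$, by $\ft_3$, and by the Harrison cochains whose coboundary lies in $\ft_4$. By Lemma~\ref{lem:standard}(2), every Harrison cocycle in $\ft_4$ belongs to $dW$. So it is enough to prove that the lattice $W_0=W\cap\sder_3(\Ztwo)$ equals $d\sder_2(\Ztwo)+\ft_3(\Ztwo)$. In this proof, ``integral'' means defined over $\Ztwo$.

Let $h\in W_0$. Then $dh\in\ft_4(\Ztwo)$. Delete the index $0$ from $dh$ and rename $4$ as $0$. The two outer terms become $h$ and its cyclic rotation, and the three other terms become faces. So rotation changes the sign of $h$ modulo $\cQ$, and $(1-\iota)h\in\cQ$. Since $(1-\iota)^2=2(1-\iota)$, we can write
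$$
(1-\iota)h=(1-\iota)(P^{1,23}+Q^{12,3}),\qquad P,Q\in\sder_2(\Q).
$$
The third component of the right hand side at $x_3=0$ is $P_2(x_1,x_2)$. So $P_2$ is integral. Then $P_1$ is integral too, because $\ad x_1$ is injective on $\Lie_2(\F)$ in weights $\ge2$. The third component of $(1-\iota)Q^{12,3}$ is $Q_2(x_1+x_2,x_3)$, so $Q$ is integral as well.

Put $K=h-P^{1,23}-Q^{12,3}-\psi$, where the integral element $\psi\in\ft_3$ is chosen by \eqref{eq:linear} so that $K_3|_{x_3=0}=0$. Then $\iota K=K$. By Lemma~\ref{lem:Xi}, $\Xi(K)=\nu(\alpha)$ with $\alpha\in\Lie_3(\Q)$. We may assume that every term of $\alpha$ contains $x_2$. On such elements $\nu$ is injective modulo 2 by Lemma~\ref{lem:kernel}, so $\alpha$ is integral.

Theorem~\ref{thm:two} now applies to the reduction of $h$. It gives $h=dH+\psi'+2h'$ with integral $H\in\sder_2$, $\psi'\in\ft_3$ and $h'\in\sder_3$. Then $h'\in W_0$, and Nakayama's lemma completes the proof.
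\end{proof}

\section{The pentagon in characteristic two}\label{sec:two}

In this section $\Bbbk=\F$. The elements $h$ and $K$ are those of Theorem~\ref{thm:two}, and $\delta=dh$.

\subsection{Decomposable cochains}

Let $\Lie_m^\res$ and $\ft_m^\res$ be the spaces of primitive elements in the enveloping algebras of $\Lie_m$ and $\ft_m$. They are closed under squaring. They have bases $\{e^{2^j}\}_{j\geq 0}$, where $e$ runs over a basis of the ordinary Lie algebra, and the bracket of any two of their elements is ordinary. We define $\tder_m^\res$ and $\sder_m^\res$ using components in $\Lie_m^\res$. The squaring operation on them is $(u^2)_i=u(u_i)+u_i^2$. Formulas \eqref{eq:commute} and \eqref{eq:linear}, the inclusion $\ft^\res\subset\sder^\res$, and the action of the maps $f^*$ carry over. We define $\cQ^\res$ and $\cN^\res$ in the same way as before. Lemma~\ref{lem:Xi} holds for them with the same proof.

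\begin{lem}\label{lem:acyclic}
A cocycle in $\sder_3^\res$ of weight $\ge2$ lies in $d\sder_2^\res$. A cocycle in $\sder_3$ of weight $\ge3$ lies in $d\sder_2$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:standard}(1), a non-zero primitive 2-cocycle of weight $k\ge2$ in the free associative algebra equals
$$
d(x_1^k)=(x_1+x_2)^k+x_1^k+x_2^k.
$$
(For $k=2$, the 2-cocycles are spanned by $x_1x_2$ and $x_2x_1$.) Its coproduct contains the terms $\binom kj x_1^j\otimes x_2^{k-j}$ for $0<j<k$. These must vanish, so $x_1^k$ is primitive. Thus $H^2(\Lie^\res)=0$ in weights $\ge2$.

Modulo $x_1^2$ and $x_2^2$, the element $d(x_1^k)$ is non-zero, while ordinary Lie polynomials of weight $\ge3$ vanish. So $\Lie_2$ contains no non-zero cocycle of weight $\ge3$.

By the K\"unneth formula, $H^3(\tder)=H^2(\Lie)$, and similarly in the restricted case. Hence our cocycle equals $dH$ with $H$ tangential. Then $H(x_1+x_2)$ is an ordinary 2-cocycle of weight $\ge3$. So it vanishes, and $H$ is special.
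\end{proof}

Define the space of \emph{decomposable} cochains by
$$
\cP=\sum_{i=0}^4d_i\,\ft_3^\res\subset\ft_4^\res .
$$

\begin{pro}\label{prop:decomposable}
If $\delta\in\cP$, then $h\in d\sder_2+\ft_3$.
\end{pro}

\begin{proof}
By Lemma~\ref{lem:standard}(3), $\delta=d(\psi+\varphi^2)$ with $\psi\in\ft_3$ and $\varphi\in\ft_3^\res$. If $\varphi\neq0$, its weight is $n/2\ge2$. Squaring induces a cosimplicial isomorphism $\ft^\res\to\ft^\res/\ft$, and $\delta$ is ordinary. Hence $d\varphi=0$, and $\varphi=dH$ with $H\in\sder_2^\res$.

Put $T=H^{1,2}+H^{12,3}$, so that $T+\varphi=H^{2,3}+H^{1,23}$. Squaring both expressions and using \eqref{eq:commute}, we get
$$
\varphi^2+[T,\varphi]=d(H^2).
$$
The element $T$ commutes with $t_{12}$ and with $t_{12}+t_{13}+t_{23}$, and $[T,t_{23}]=[\varphi,t_{23}]$. So $[T,\varphi]\in\ft_3$. Thus $\delta=d\psi'$ with $\psi'=\psi+[T,\varphi]\in\ft_3$. Now apply Lemma~\ref{lem:acyclic} to $h+\psi'$.
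\end{proof}

Let $\lambda:\ft_4^\res\to\Lie_3^\res$ be the projection $\beta\mapsto\beta_4|_{x_4=0}$ from \eqref{eq:linear}. Its kernel is contained in $\cP$. The space $\cP_0=\lambda(\cP)$ consists of the elements
\begin{equation}\label{eq:P0}
F_0(x_2,x_3)+F_1(x_1+x_2,x_3)+F_2(x_1,x_2+x_3)+\psi_3,\qquad F_i\in\Lie_2^\res,\ \psi\in\ft_3^\res.
\end{equation}
Thus $\ul D\in\cP$ if and only if $D\in\cP_0$. Third components of elements of $\cQ^\res$ lie in $\cP_0$.

The fourth component of the equation $dh=\delta$ reads
\begin{equation}\label{eq:fourth}
h_3(x_2,x_3,x_4)+h_3(x_1+x_2,x_3,x_4)+h_3(x_1,x_2+x_3,x_4)+h_3(x_1,x_2,x_3+x_4)=\delta_4 .
\end{equation}
Setting $x_4=0$, we obtain
\begin{equation}\label{eq:h3}
\delta\equiv\ul{h_3}\pmod{\cP}.
\end{equation}

For $T\subset\{0,\dots,4\}$, let $I_T$ be the set of elements of $\ft_4^\res$ which lie in the two-sided ideal of $U(\ft_4)$ generated by the $t_{ij}^2$ with $i,j\in T$.

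\begin{lem}\label{lem:rotate}
If $\delta\in\cP+I_T$, then $\delta\in\cP+I_{T+1}$, where indices are taken modulo $5$.
\end{lem}

\begin{proof}
The space $\cP$ is invariant under the cyclic rotation of $0,\dots,4$. Delete the index $0$ from the equation $d\delta=0$ and rename $5$ as $0$. The two outer terms become $\delta$ and its rotation, and the other four lie in $\cP$.
\end{proof}

\subsection{Folding}\label{sec:fold}

Let $U=\F\langle y_1,y_2,y_3\rangle$. We identify its primitive elements with $\Lie_3^\res$. Let $\partial$ be the derivation of $U$ with $\partial y_1=0$ and $\partial y_2=\partial y_3=1$. It has square zero and kills all primitive elements of weight $\ge2$. Form the algebra $U\oplus U\theta$ with
$$
\theta^2=0,\qquad [\theta,w]=\partial w\quad(w\in U),
$$
and let $\pi$ be its projection onto $U$. Put $A=y_3^2$. Define an algebra homomorphism
$$
\kappa:\F\langle x_1,\dots,x_4\rangle\to U\oplus U\theta,\qquad
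x_1\mapsto y_1,\quad x_2\mapsto y_2,\quad x_3\mapsto y_3+A\theta,\quad x_4\mapsto A\theta .
$$
Then $\kappa(x_3+x_4)=y_3$, while $\kappa(x_3^2)=\kappa(x_4^2)=0$.

For primitive $w,w'$ with $w'$ of weight $\ge2$, we have $[w,w'\theta]=[w,w']\theta+w'\partial w$. Hence $\kappa$ sends a primitive element of weight $\ge2$ to $w'+w''\theta$, where $w'$ and $w''$ are primitive of weight $\ge2$. For such elements,
\begin{equation}\label{eq:commA}
[A\theta,w'+w''\theta]=[A,w']\,\theta .
\end{equation}
We define the \emph{folding map} by
$$
\rho:\ft_4^\res\to\Lie_3^\res,\qquad\rho(\beta)=\pi\kappa(\beta_4).
$$

\begin{lem}\label{lem:fold}
For every $\beta\in\delta+\cP$, one has $\delta\equiv\ul{\rho(\beta)}$ modulo $\cP$.
\end{lem}

\begin{proof}
Let $D\in\Lie_3^\res$. The map $\pi\kappa$ sends $D(x_2,x_3,x_4)$ and $D(x_1+x_2,x_3,x_4)$ to $F(y_2,y_3)$ and $F(y_1+y_2,y_3)$ for some $F\in\Lie_2^\res$. The images of $x_1$, $x_2+x_3$ and $x_4$ lie in $\ker\partial\oplus(\ker\partial)\theta$, where $\theta$ is central and $\pi$ is multiplicative. So $D(x_1,x_2+x_3,x_4)$ is sent to $D(y_1,y_2+y_3,0)$. These three images lie in $\cP_0$. Finally, $D(x_1,x_2,x_3+x_4)$ is sent to $D$.

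Taking $D=\psi_3$ with $\psi\in\ft_3^\res$, we see that $\rho(\cP)\subset\cP_0$. Taking $D=h_3$, we get $\rho(\delta)\equiv h_3$ modulo $\cP_0$ from \eqref{eq:fourth}. It remains to use \eqref{eq:h3}.
\end{proof}

\begin{lem}\label{lem:step}
Let $S\subset\{1,2\}$. If $\delta\in\cP+I_{S\cup\{3,4\}}$, then $\delta\in\cP+I_{S\cup\{4\}}$.
\end{lem}

\begin{proof}
Put $T=S\cup\{3,4\}$ and choose $\beta\in(\delta+\cP)\cap I_T$ of weight $n$. The Lie algebra $\ft_4$ acts on the quotient of $\F\langle x_1,\dots,x_4\rangle$ by the $x_i^2$ with $i\in T$. For $i,j\in T$, the derivation $t_{ij}$ sends $x_i$ and $x_j$ to $(x_i+x_j)^2$ and kills $x_i+x_j$. Hence $t_{ij}^2$ acts by zero, and so does $\beta$. In particular, $[x_4,\beta_4]=0$ in this quotient.

Let $U_S$ be the quotient of $U$ by the $y_i^2$ with $i\in S$. The maps $\partial$ and $\kappa$ descend to the quotients. By \eqref{eq:commA}, $\rho(\beta)$ commutes with $y_3^2$ in $U_S$. Since $\F[y_3]$ is a free factor of $U_S$, the centralizer of $y_3^2$ is $\F[y_3]$. So $\rho(\beta)=\varepsilon y_3^n$ in $U_S$, with $\varepsilon\in\F$. If $\varepsilon\neq0$, then $y_3^n$ is primitive and belongs to $\cP_0$. Thus $\ul{\rho(\beta)}\in\cP+I_{S\cup\{4\}}$, and Lemma~\ref{lem:fold} applies.
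\end{proof}

To use this lemma we need an initial case.

\begin{lem}\label{lem:start}
One has $\delta\in\cP+I_{\{0,1,2,4\}}$.
\end{lem}

\begin{proof}
Suppose that four elements $z_0,\dots,z_3$ of an algebra have square zero and sum zero. Then $[z_0,z_1]=(z_0+z_1)^2=[z_2,z_3]$ commutes with all of them. So all their brackets of length $\ge3$ vanish. It follows that $\ul{h_3}$ lies in the restricted Lie ideal generated by $t_{04}^2,t_{14}^2,t_{24}^2,t_{34}^2$ inside the free restricted Lie algebra on $t_{04},t_{14},t_{34}$. By \eqref{eq:h3} and Lemma~\ref{lem:fold}, it suffices to show that $\ul{\rho(\beta)}\in\cP+I_{\{0,1,2,4\}}$ for all $\beta$ in this ideal.

Put $y_0=y_1+y_2+y_3$ and
$$
R=\F\langle x_1,\dots,x_4\rangle/(x_0^2,\dots,x_4^2),\qquad \bar U=U/(y_0^2,y_1^2,y_2^2).
$$
The homomorphism $\kappa$ descends to $R\to\bar U\oplus\bar U\theta$. Here $\theta$ commutes with $y_0$ and $y_1$, and $[\theta,y_2]=1$. Let $E\subset\bar U$ be the restricted Lie subalgebra generated by
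$$
p_1=[y_0,y_1],\qquad p_2=[y_0,y_2],\qquad s=[y_0,[y_1,y_2]].
$$

\emph{Step 1: the action of $t_{04},t_{14},t_{34}$ can be folded.} Define derivations of $\bar U\oplus\bar U\theta$ on the generators $y_0,y_1,y_2,\theta$, listing only the non-zero values:
$$
\tau_3(\theta)=1,\qquad \tau_1(y_1)=[y_1,A]\theta,\qquad \tau'(y_0)=[y_0,A]\theta .
$$
They respect the relations. Put $\tau_0=\tau'+\ad(A\theta)$. One finds
$$
\tau_3(A\theta)=A,\qquad\tau_1(A\theta)=[y_1,A]\theta,\qquad\tau_0(A\theta)=[y_0,A]\theta.
$$
Recall that $t_{04}=t_{14}+t_{24}+t_{34}$ kills $x_0$, sends $x_i$ to $[x_i,x_4]$ for $i=1,2,3$, and sends $x_4$ to $[x_4,x_0]$. Checking on the generators $x_0,x_1,x_2,x_4$ of $R$, we obtain $\tau_i\kappa=\kappa\,t_{i4}$ for $i=0,1,3$.

\emph{Step 2: the $\tau_i$ preserve the restricted Lie algebra $E\oplus E\theta$.} In $\bar U$ we have $A=p_1+p_2+[y_1,y_2]$, and $[y_i,y_j]$ commutes with $y_i$ and $y_j$ for $i,j\le2$. Hence
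$$
[y_0,A]=s,\qquad [y_1,A]=[y_1,p_2],\qquad [y_2,A]=[y_2,p_1].
$$
This gives the following table, which proves the claim:
$$
\begin{array}{c|cccc}
 & p_1 & p_2 & s & \theta\\ \hline
\tau_0 & [p_1,p_2]\theta & s+[p_1,p_2]\theta & [s,p_1+p_2]\theta & 0\\
\tau_1 & [p_1,p_2]\theta & 0 & [p_1,p_2]+[s,p_2]\theta & 0\\
\tau_3 & 0&0&0&1
\end{array}
$$

\emph{Step 3: computation of $\rho(\beta)$.} The elements $t_{14}^2,t_{24}^2,t_{34}^2$ act on $R$ by zero. The element $t_{04}^2$ acts by $\ad[x_0,x_4]$, and $\kappa[x_0,x_4]=s\theta$. By Steps 1 and 2, every $\beta$ in our ideal acts on $R$ as $\ad e$, where $e$ is primitive and $\kappa(e)\in E\oplus E\theta$. Then $[x_4,\beta_4+e]=0$. By \eqref{eq:commA}, the element $\rho(\beta)+\pi\kappa(e)$ commutes with $A$ in $\bar U$.

Put $a=y_0+y_1$ and $b=y_0+y_2$. Then $\bar U=\F\langle a,b\rangle\oplus\F\langle a,b\rangle y_0$, with $[y_0,a]=a^2$, $[y_0,b]=b^2$ and $A=[a,b]$. The primitive elements of weight $\ge2$ lie in the free algebra $\F\langle a,b\rangle$. The centralizer of $[a,b]$ in this algebra is a polynomial ring in one variable \cite{Be}. Since $[a,b]$ is not a square, the centralizer is $\F[A]$. Thus $\rho(\beta)\in E+\F\,y_3^n$ in $\bar U$. As before, the term $y_3^n$ can only occur if it lies in $\cP_0$.

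\emph{Step 4: $E$ comes from a face.} In $\ft_4^\res$, modulo $I_{\{0,1,2,4\}}$, we have
$$
(t_{12}+t_{13})^2=(t_{01}+t_{14})^2\equiv[t_{01},t_{14}]=[t_{04},t_{14}]=\ul{p_1}.
$$
Similarly, $(t_{12}+t_{23})^2\equiv\ul{p_2}$. Moreover, $\ul s=[t_{04},[t_{14},t_{12}]]=[t_{12},\ul{p_1}]$. So the restricted Lie algebra generated by $\ul{p_1},\ul{p_2},\ul s$ is contained in $d_4\ft_3^\res+I_{\{0,1,2,4\}}$.
\end{proof}

\begin{pro}\label{prop:diagonal}
One has $\delta\in\cP+I_{\{1,4\}}$. If $\delta\in\cP+I_{\{3,4\}}$, then $\delta\in\cP$.
\end{pro}

\begin{proof}
Start from Lemma~\ref{lem:start}, and apply Lemmas~\ref{lem:rotate} and \ref{lem:step} alternately:
$$
\{0,1,2,4\}\ \xrightarrow{+2}\ \{1,2,3,4\}\ \longrightarrow\ \{1,2,4\}\ \xrightarrow{+2}\ \{1,3,4\}\ \longrightarrow\ \{1,4\}.
$$
The second statement is Lemma~\ref{lem:step} for $S=\varnothing$.
\end{proof}

It remains to pass from the diagonal $\{1,4\}$ of the pentagon to its side $\{3,4\}$.

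\subsection{Two lemmas on free algebras}

The first lemma will allow us to complete the terms $F_i$ in \eqref{eq:P0} to special derivations. For $\sigma\in\F\langle x,y\rangle$ without constant term, write $\sigma=(\partial_x\sigma)x+(\partial_y\sigma)y$.

\begin{lem}\label{lem:integrate}
Let $\sigma\in\Lie_2$ be an ordinary Lie polynomial in $x,y$ of weight $n+1$ such that
$$
\partial_x\sigma\in x\,\F\langle x,y\rangle+\Lie_2^\res+\F\,(x+y)^n .
$$
Then $\sigma\in[x,\Lie_2^\res]$.
\end{lem}

\begin{proof}
After the substitution $y\mapsto x+y$, the hypothesis becomes
$$
\partial_x\sigma+\partial_y\sigma\in x\,\F\langle x,y\rangle+\Lie_2^\res+\F\,y^n.
$$
All elements of $[x,\Lie_2^\res]$ satisfy it. So it is enough to show that the part $\sigma_p$ of lowest degree $p$ in $y$ lies in $[x,\Lie_2^\res]$. Here $1\le p\le n$, and $\partial_y\sigma_p\in x\,\F\langle x,y\rangle+\ell$ for some primitive $\ell$ of degree $p-1$ in $y$.

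Encode the product $(\ad_x^{i_1}y)\cdots(\ad_x^{i_p}y)$ by the monomial $u_1^{i_1}\cdots u_p^{i_p}$. The primitive elements of degree $p$ in $y$ then correspond to the polynomials whose shuffle sums vanish, and $\ad x$ corresponds to multiplication by $u_1+\dots+u_p$. This factor is symmetric, so dividing by it preserves the shuffle relations. We must therefore show that $\sigma_p$ vanishes on the hyperplane $\sum u_i=0$.

This is clear for $p=1$. For $p=2$ it holds because $\sigma_2$ is a sum of terms $u_1^iu_2^j+u_1^ju_2^i$. Let $p\ge3$. The coefficient of the word $x^{a_0}y\cdots yx^{a_p}$ in $\sigma_p$ is the coefficient of $s_0^{a_0}\cdots s_p^{a_p}$ in $\sigma_p(s_0+s_1,\dots,s_{p-1}+s_p)$. So our hypothesis says that
$$
\sigma_p(u_1,\dots,u_p)=\ell(u_1,\dots,u_{p-1})\qquad\text{if }\textstyle\sum u_i=0.
$$
Restrict the shuffle relation $\sum_{j=1}^p\sigma_p(u_2,\dots,u_j,u_1,u_{j+1},\dots,u_p)=0$ to the hyperplane. The terms with $j<p$ add up to a shuffle sum of $\ell$, which vanishes. Hence $\sigma_p(u_2,\dots,u_p,u_1)=0$ on the hyperplane.
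\end{proof}

The second lemma is an injectivity statement.

\begin{lem}\label{lem:rigid}
Let $C=\F\langle x_1,x_2,x_3\rangle/(x_3^2)$, and let $J\subset C$ be the two-sided ideal generated by $x_1^2$. Suppose that $v\in J$ commutes with $x_3$ and that $t_{12}(v)\in\nu(C)$. Then $v=0$.
\end{lem}

\begin{proof}
Write $y=x_1$, $x=x_2$, $z=x_3$. Let $t_{12}(v)=\nu(\alpha)$, where every word of $\alpha$ contains $x$. Right multiplication by $y+z$ is injective on $\F\langle y,z\rangle/(y^2,z^2)$. The graded algebra of $\F\langle y,z\rangle/(z^2)$ for the powers of the ideal $(y^2)$ is a free right module over this quotient. So Lemma~\ref{lem:kernel} applies to $\nu$, both on $C$ and on $\bigoplus_m J^m/J^{m+1}$.

Since $\ad z$ commutes with $t_{12}$ and $\nu$, we have $\nu[z,\alpha]=0$, and hence $[z,\alpha]=0$. Define three derivations, listing only their non-zero values on generators:
$$
c(y)=[x+z,y],\qquad b_0(y)=[z,y],\qquad b_1(x)=[x,y].
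$$
Put $b=b_0+b_1$. Then $b=\nu+\ad z$ and $c=t_{12}+b$. Our equation becomes
\begin{equation}\label{eq:cycle}
c(v)+b(\alpha+v)=0 .
\end{equation}

\emph{Step 1: reduction to one module.} Put $\bar C=C/J$ and $M=\bar C/\bar Cy$. The basis of words shows that $J/J^2=\bar C\otimes_{\F[y]/(y^2)}\bar C$, and that $J^m/J^{m+1}$ is the $m$-th tensor power of this bimodule over $\bar C$. Since $\bar C$ is a Hopf algebra, for $m\geq1$ the map
\begin{equation}\label{eq:tensor}
M\otimes (J^{m-1}/J^m)\to J^m/J^{m+1},\qquad w\otimes r\mapsto \ad_w(y^2)\,r
\end{equation}
is an isomorphism. Our derivations act on the left hand side by the Leibniz rule. Their action on $M$ is obtained by identifying $w$ with $\ad_w(y^2)$. Let $N\subset M$ be the part of degree $0$ in $x$. It is stable under $b$. We will prove that
\begin{equation}\label{eq:injective}
M\oplus M/N\to M/N,\qquad (u,k)\mapsto c(u)+b(k)\quad\text{is injective.}
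\end{equation}

Assume this, and suppose that $(v,\alpha)\ne0$. Let $m$ be maximal with $v,\alpha\in J^m$. If $m\ge1$, filter \eqref{eq:tensor} by the weight of the second factor. Then \eqref{eq:cycle} and \eqref{eq:injective} give $v\in J^{m+1}$. For $m=0$ this holds by assumption. Hence $\nu(\alpha)\in J^{m+1}$, and so $\alpha\in J^{m+1}$. This is a contradiction.

\emph{Step 2: the leading term.} Let $B=\F\langle x,z\rangle/(z^2)$. Let $B'=B/\F1$, with the adjoint action of $B$, which we denote by a dot. The part $M_j$ of degree $j$ in $y$ is spanned by the words $w_0yw_1\cdots yw_j$ with $w_i\in B$. Thus
$$
M_j=B\otimes B'^{\otimes j}.
$$
The operators $c$ and $b_0$ preserve $M_j$, and $b_1$ maps $M_j$ to $M_{j+1}$. For $w_0\in B$ and $w\in B'^{\otimes j}$,
$$
c(w_0\otimes w)=w_0(x+z)\otimes w+w_0\otimes(x+z)\cdot w,\qquad
b_0(w_0\otimes w)=w_0z\otimes w+w_0\otimes z\cdot w .
$$
So $M_j$ is a free right $B$-module on $1\otimes B'^{\otimes j}$, on which the generators $x+z$ and $z$ act by $c$ and $b_0$. In particular, $c$ is injective, $\ker b_0=\mathrm{im}\,b_0$, and
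$$
M_j=(1\otimes B'^{\otimes j})\oplus\mathrm{im}\,c\oplus\mathrm{im}\,b_0.
$$
The same holds if $B'^{\otimes j}$ is replaced by a submodule or a quotient module. The map $\gamma(w_0\otimes w)=w_0\cdot w$ kills $\mathrm{im}\,c$ and $\mathrm{im}\,b_0$. The space $N\cap M_j$ is spanned by $1\otimes z^{\otimes j}$ and its image under $b_0$.

Suppose that $c(u)+b(k)\in N$, that every word of $k$ contains $x$, and that $(u,k)\neq0$. Let $j$ be minimal with $(u_j,k_j)\ne0$. The equation in $M_j$ gives $u_j=0$ and $b_0k_j=0$. The equation in $M_{j+1}$ gives $\gamma(b_1k_j)=0$, because $b_1$ and $\gamma$ preserve the degree in $x$.

\emph{Step 3: the next term.} Write $k_j=b_0\mu$ with $\mu=\sum w_0\otimes w$. The derivation $[b_0,b_1]$ kills $y$ and $z$, and sends $x$ to $[x,[z,y]]$. On $\bar C$ it coincides with $\ad[z,y]$. Hence
$$
[b_0,b_1]\mu=zy\mu+yz\mu+\mu yz\quad\text{in }M.
$$
Applying $\gamma$, we obtain
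\begin{equation}\label{eq:shift}
\bar k_j=\sum w_0\cdot(w\otimes z),
\end{equation}
where $\bar k_j$ is the image of $k_j$ in $B'^{\otimes(j+1)}$. This holds for every choice of $\mu$.

Let $Z=B\cdot z$. It consists of primitive elements, and we regard it as a submodule of $B'$. Put $Q_i=B'^{\otimes(j-i)}\otimes Z^{\otimes i}$. Suppose that $\mu\in B\otimes Q_i$ with $i<j$. By \eqref{eq:shift}, the image of $k_j$ in $B\otimes(Q_0/Q_{i+1})$ lies in $1\otimes(Q_0/Q_{i+1})$. It also lies in $\mathrm{im}\,b_0$, so it vanishes. Hence $k_j\in B\otimes Q_{i+1}$, and we can choose $\mu$ in this submodule. By induction we can take $\mu\in B\otimes Z^{\otimes j}$. Then $\bar k_j\in Z^{\otimes(j+1)}$.

Consider the terms of $k_j$ whose first factor has maximal weight. Since $b_0k_j=0$, these first factors $p$ satisfy $pz=0$. So they have positive weight and lie in $Z$. The coproduct of $pz$ gives $p\otimes z=z\otimes p$, whence $p\in\F z$. It follows that $k_j=b_0(1\otimes w)$ for some $w$. Now \eqref{eq:shift} reads $z\otimes w=w\otimes z$. So $w\in\F z^{\otimes j}$ and $k_j\in N$. Therefore $k_j=0$, which contradicts the choice of $j$ and proves \eqref{eq:injective}.
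\end{proof}

\subsection{Trivializing the cocycle}

We can now prove the remaining statement.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We will add to $K$ several $\iota$-invariant elements of $\cQ^\res$. By \eqref{eq:h3} and Lemma~\ref{lem:Xi}, the following properties hold initially and after each such change:
$$
K\in\sder_3^\res,\qquad \iota K=K,\qquad \Xi(K)\in\cN^\res,\qquad \delta\equiv\ul{K_3}\pmod{\cP}.
$$
The substitution $\iota$ exchanges $x_0$ with $x_2$ and $x_1$ with $x_3$. In components, the invariance of $K$ gives
\begin{equation}\label{eq:iota}
\iota(K_2)=K_2,\qquad \iota(K_3)=K_1+K_2 .
\end{equation}
Below, $\equiv$ denotes equality modulo the ideal $(x_1^2)$.

\emph{Step 1: removing faces.} The Lie algebra $\ft_3$ preserves the ideal $(x_1^2)$ of $U(\Lie_3)$. So the ideal of $U(\ft_4)$ generated by $t_{14}^2$ is $(x_1^2)\otimes U(\ft_3)$, and $\lambda(I_{\{1,4\}})\subset(x_1^2)$. By Proposition~\ref{prop:diagonal},
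$$
K_3\equiv F_0(x_2,x_3)+F_1(x_1+x_2,x_3)+F_2(x_1,x_2+x_3)+\psi_3 .
$$
The contributions of powers of $t_{12}$, $t_{23}$ and $t_{13}+t_{23}$ can be absorbed into $F_0$ and $F_1$. So we may assume that $\psi$ lies in the restricted subalgebra generated by $[\ft_3,\ft_3]$. Then $\iota\psi=\psi$, and after adding $\psi$ to $K$ we have $\psi=0$.

Put $\sigma_i(x,y)=[y,F_i(x,y)]$. Since $K$ is special,
$$
\sigma_0(x_2,x_3)+\sigma_1(x_1+x_2,x_3)+\sigma_2(x_1,x_2+x_3)\in[x_1,\Lie_3^\res]+[x_2,\Lie_3^\res]+(x_1^2).
$$
Extract the words in which $x_1$ occurs exactly once, as the last letter. This shows that $\sigma_1$ satisfies the hypothesis of Lemma~\ref{lem:integrate}. So $\sigma_1=[x,G_1]$ with $G_1\in\Lie_2^\res$. Setting $x_1=0$ then gives $\sigma_0=[x,G_0]$. Thus the derivations $H_i=(G_i,F_i)$, $i=0,1$, are special. After adding $(1+\iota)(H_0^{2,3}+H_1^{12,3})$ to $K$, we have
\begin{equation}\label{eq:K3}
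K_3\equiv F(x_1,w),\qquad w=x_2+x_3,
\end{equation}
for some $F\in\Lie_2^\res$.

\emph{Step 2: the other components.} Use the free variables $x_1,x_2,w$. The condition that $K$ is special reads
$$
[x_1,K_1]+[x_2,K_2+K_3]\equiv[w,F(x_1,w)].
$$
Let $G(x_1,w)$ be the value of $K_1$ at $x_2=0$. Subtracting from this equation its value at $x_2=0$, we get
$$
[x_1,K_1+G]+[x_2,K_2+K_3]\equiv0 .
$$
Put $B=\F\langle x_1,x_2\rangle/(x_1^2)$. The part of $B*\F[w]$ of positive degree in $w$ is a free module for the adjoint action of $B$. In a free module, the equation $x_1\alpha+x_2\alpha'=0$ forces $\alpha'=0$ and $\alpha\in\mathrm{im}\,x_1$. Therefore
\begin{equation}\label{eq:K2}
K_2+K_3\equiv F'(x_1,x_2)
\end{equation}
for some $F'$, and $K_1+G\in B+\mathrm{im}(\ad x_1)$ modulo $x_1^2$. Hence, at $x_1=0$, all the $K_i$ are linear combinations of $w^n$ and $x_2^n$.

If $n$ is not a power of 2, these combinations vanish because they are primitive. If $n$ is a power of 2, consider the tuples
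$$
(0,0,w^n,w^n),\qquad (0,(x_1+x_2)^n,(x_1+x_2)^n,0),\qquad (x_0^n,0,x_2^n,0).
$$
They are $\iota$-invariant sums of faces, and adding them preserves the form of \eqref{eq:K3} and \eqref{eq:K2}. They change the pair $(K_1+K_2,K_2+K_3)|_{x_1=0}$ by $(w^n,0)$, $(0,x_2^n)$ and $(x_2^n,x_2^n)$ respectively. So in all cases we can arrange that
$$
(K_1+K_2)|_{x_1=0}=(K_2+K_3)|_{x_1=0}=0 .
$$

\emph{Step 3: using the symmetry.} By \eqref{eq:iota}, $K_3|_{x_3=0}=0$. With \eqref{eq:K3} this gives $F\equiv0$, so $K_3\equiv0$. Then $K_2|_{x_1=0}=0$, and \eqref{eq:iota} gives $K_2|_{x_3=0}=0$. With \eqref{eq:K2} this gives $F'\equiv 0$, so $K_2\equiv0$. Applying \eqref{eq:iota} once more, we conclude that
$$
K_2,K_3\in(x_1^2),\qquad K_1,K_2\in(x_3^2).
$$

\emph{Step 4: conclusion.} Let $v$ be the image of $K_3$ in $C=\F\langle x_1,x_2,x_3\rangle/(x_3^2)$. It lies in $J$. It commutes with $x_3$, because $K$ is special and $K_1=K_2=0$ in $C$. By \eqref{eq:Xi}, the image of $\Xi(K)$ in $C$ is $t_{12}(v)$. Since $K_3|_{x_3=0}=0$, Lemma~\ref{lem:Xi}(2) gives $t_{12}(v)\in\nu(C)$.

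By Lemma~\ref{lem:rigid}, $v=0$. Thus $\ul{K_3}\in I_{\{3,4\}}$, and $\delta\in\cP+I_{\{3,4\}}$. Proposition~\ref{prop:diagonal} gives $\delta\in\cP$, and Proposition~\ref{prop:decomposable} gives $h\in d\sder_2+\ft_3$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and \ref{thm:GC}.

\begin{rmk}
The Harrison condition cannot be dropped from Theorem~\ref{thm:main}. In weight $3$, the normalized complex of $\ft$ has two non-zero terms, in degrees $3$ and $4$, and both have dimension $2$. The weight $3$ element of the Grothendieck--Teichm\"uller Lie algebra lies in the kernel of the differential, so the cokernel is non-zero. In our proof, the Harrison condition enters only through Proposition~\ref{prop:relation}.
\end{rmk}

\end{document}
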